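\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\qed}{\hfill$\Box$\par\medskip\par\relax}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\1}[1]{{\mathbf 1}\{#1\}}
\allowdisplaybreaks

\newtheorem{theo}{Theorem}[section]
\newtheorem{lmm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rmk}{Remark}[section]

\title{Random walks on critical dynamical percolation\\ on trees and in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider random walk on dynamical percolation, where each edge is
resampled at rate~$\mu\le1$ and is open with probability~$p$. We prove that at
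$p=p_c$ the speed on a regular tree and the diffusion constant on~$\Z^d$,
$d\ge11$, are both of order~$\mu^{3/4}$. The earlier bounds placed them between
$\mu$ and~$\mu^{1/2}$, up to a logarithm. We also find the order uniformly
in~$p$: it is $\mu/(p_c-p+\mu^{1/4})$ for $p_c/2\le p\le p_c$, and at most
$\mu^{3/4}+(p-p_c)^3$ for $p\ge p_c$, with a matching lower bound on trees.
The proofs use the reversibility of the environment seen from the walker to
identify the speed with an effective conductance.
\\[.3cm]\textbf{Keywords:} dynamical percolation, rate of escape, diffusion
constant, effective conductance, critical exponents
\\[.3cm]\textbf{AMS 2020 subject classifications:} 60K37, 60K35, 82B43
\end{abstract}

\section{Introduction}
This paper is about a random walk on a network that changes in time. Every
edge of an infinite graph is resampled at rate~$\mu$ and is then open with
probability~$p$. The walk $(X_t)$ can cross only open edges. On a regular tree
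its motion is measured by the speed $\lim|X_t|/t$, and on~$\Z^d$ by the
diffusion constant $\lim\E|X_t|^2/t$. We write $D(p,\mu)$ for either quantity.
As $\mu\to0$, it is of order~$\mu$ when $p<p_c$ and of order~$1$ when $p>p_c$.
The problem is to find its order at the critical point. We show that
\[
 D(p_c,\mu)\asymp\mu^{3/4}
\]
on regular trees and on~$\Z^d$ with $d\ge11$, see Theorem~\ref{t_crit}.
Theorems~\ref{t_sub} and~\ref{t_super} describe how this regime joins the
other two.

The model was introduced by Peres, Stauffer and Steif~\cite{PSS}, who treated
the subcritical phase on~$\Z^d$. Mixing times were studied further
in~\cite{PSoS,HeSo}, and variants of the walk in~\cite{AGSS,CS}. The work
closest to ours is by Gu, Jiang, Peres, Shi, Wu and Yang. In~\cite{Gu1} they
consider nonamenable transitive unimodular graphs. They determine the order of
the speed for fixed $p\ne p_c$, and show that at~$p_c$ it is
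$O(\sqrt{\mu\log(1/\mu)})$. In~\cite{Gu2} they treat supercritical~$\Z^d$, and
prove $D(p_c,\mu)=O(\mu^{1/2}\log(1/\mu))$ for $d\ge11$. The true order
at~$p_c$ is left open in both papers. To our knowledge, it has not been
determined since for any graph with $p_c<1$.

Our starting point is the work of Gantert, M\"uller, Popov and
Vachkovskaia~\cite{GMPV} on Galton--Watson trees with static random
conductances, which builds on~\cite{LPP}. From a reversible measure for the
environment observed by the particle, they obtain a formula for the speed in
terms of effective conductances, and then estimate it by monotonicity. Their
formula can be read as saying that the speed is proportional to the mean
conductance through an edge, from infinity on one side to infinity on the
other. For a changing environment the series and parallel laws are lost, but
this statement survives on the network of pairs (position, configuration), see
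Remark~\ref{r_cond}. In this form it is a variational formula of the kind
long known for diffusion constants~\cite{KV,DFGW,Sp}, so that trees and
lattices can be treated together. It reduces the problem to static
percolation.

The exponent has a simple explanation. A critical cluster of intrinsic
radius~$r$ has about $r^2$ vertices, and the walk crosses it in time~$r^3$.
The refreshes cut it in time $1/(\mu r)$. The two times agree when
$r=\mu^{-1/4}$, and then $D$ is of order $r^{-3}$. For the upper bound we build
a potential from a randomly shifted Voronoi partition of the clusters. Random
shifts of this kind appear in~\cite{MPX}, and random partitions were used to
bound walks on critical clusters in~\cite{GL}. For the lower bound we use
an explicit computation on the tree, and a comparison of adjacent clusters
on~$\Z^d$.

Section~\ref{s_model} defines the model and lists the percolation results we
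use. The variational formula is proved in Section~\ref{s_env}. The main
results are stated in Section~\ref{s_main} and proved in
Section~\ref{s_proofs}. Section~\ref{s_open} collects some open questions.

\section{The model}\label{s_model}
Throughout, $G$ is either the nearest-neighbour lattice $\Z^d$ with $d\ge11$,
or the tree~$\T$ in which all degrees equal $b+1\ge3$. We denote its degree
by~$\Delta$, its edge set by~$E$, and its critical probability for bond
percolation by~$p_c$. We view~$G$ as the Cayley graph of a group~$\Gamma$ with
identity~$o$; for~$\T$ this is the free product of $b+1$ groups of order two.
The group acts on~$G$ by left multiplication. Let $\P=\P_p$ be the
Bernoulli($p$) product measure on $\Omega=\{0,1\}^E$. The same letter is used
when further randomness is added. An edge~$e$ is open in $\eta\in\Omega$ if
$\eta(e)=1$.

The process $(X_t,\eta_t)$ starts from $X_0=o$ and $\eta_0\sim\P$. Each edge is
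resampled at rate $\mu\ge0$, independently of the others. The walker jumps
across each open edge at its position at rate~$1/\Delta$.

We embed~$G$ in a Hilbert space~$H$. For~$\Z^d$, let $H=\R^d$ and $\iota(x)=x$.
For~$\T$, let $H=\ell^2(E)$ and let $\iota(x)$ be the indicator of the path
from~$o$ to~$x$. Then $\|\iota(x)\|^2$ is the squared Euclidean norm in the
first case, and the distance~$|x|$ from~$o$ in the second. Define
\begin{equation}\label{defD}
 D(p,\mu)=\lim_{t\to\infty}\frac1t\,\E\|\iota(X_t)\|^2 .
\end{equation}
The limit exists by Proposition~\ref{p_var}. On~$\T$, for $\mu>0$, the ratio
$|X_t|/t$ converges a.s.\ to a constant~\cite{Gu1}. By uniform integrability
this constant is $D(p,\mu)$.

Each $g\in\Gamma$ extends to an affine isometry of~$H$ with
$g\iota(x)=\iota(gx)$. On~$\T$ this isometry permutes the coordinates and
replaces finitely many of them, $u_e$, by $1-u_e$. We often use the mass
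transport identity
\[
 \sum_y\E F(o,y,\eta)=\sum_y\E F(y,o,\eta)
\]
for $\Gamma$-invariant~$F$. It follows by translating the $y$-th term
by~$y^{-1}$.

Let $\K(x)$ be the open cluster of~$x$, let $K=\K(o)$, and let $\ell(x,y)$ be
the distance in the open subgraph. A geodesic is a shortest open path. Put
$\tau(x)=\P[o\lr x]$ and $\chi=\chi(p)=\E|K|$. If $oo'$ is an open edge, its
two \emph{sides} are
\[
 S=\{y\in K:\ell(o,y)<\ell(o',y)\},\qquad S'=K\setminus S .
\]
Since $G$ is bipartite, $|\ell(o,y)-\ell(o',y)|=1$ for all $y\in K$. Geodesics
from~$o$ to points of~$S$ stay in~$S$, and geodesics from~$o'$ to points
of~$S'$ stay in~$S'$.

Constants $c,C>0$, and those implicit in $\lesssim$ and~$\asymp$, depend only
on~$G$ and on the order of the moment under consideration. We use the BK
inequality, the tree-graph bounds of~\cite{AN}, and the following facts.
In (F1) and (F3), $p\in[p_c/2,p_c)$.
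\begin{itemize}
\item[(F1)] $\chi\asymp(p_c-p)^{-1}$, $\chi'(p)\gtrsim\chi^2$, and
$\E|K|^m\lesssim\chi^{2m-1}$ for integers $m\ge1$.
\item[(F2)] $\P_{p_c}[|K|\ge n]\lesssim n^{-1/2}$.
\item[(F3)] $\P[\max_{y\in K}\|\iota(y)\|\ge n]\lesssim
n^{-2}\exp(-cn\sqrt{p_c-p})$ for $n\ge1$. Consequently
$\E\max_{y\in K}\|\iota(y)\|^{2m}\lesssim\chi^{m-1}$ for $m\ge2$.
\item[(F4)] On $\Z^d$, $\tau(x)\lesssim(1+|x|)^{2-d}$ for $p\le p_c$.
Consequently the five-fold convolution satisfies $\sup_x\tau^{*5}(x)\lesssim1$.
\end{itemize}
On~$\T$, (F1)--(F3) are standard facts about branching processes. On~$\Z^d$,
(F4) is due to~\cite{HS,Ha,FH}. It implies the triangle condition, and hence
(F1) by~\cite{AN} and (F2) by~\cite{BA}. Fact~(F3) is proved
in~\cite{CHS,HMS}. Note that $\tau^{*j}\le\tau^{*(j+1)}$, because $\tau(o)=1$.

\section{The environment seen from the walker}\label{s_env}
In this section we express $D(p,\mu)$ as a minimal energy. The first lemma
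says that~$\P$ is reversible for the environment $X_t^{-1}\eta_t$ seen from
the walker, in a form that keeps track of the displacement.

\begin{lmm}\label{l_rev}
Let $Z_t=(X_t,\eta_t)$. If $F$ is invariant under the diagonal action
of~$\Gamma$, and is nonnegative or integrable, then
$\E F(Z_0,Z_t)=\E F(Z_t,Z_0)$.
\end{lmm}

\noindent\textit{Proof.} The jump rates are symmetric for fixed~$\eta$, and
resampling is reversible for~$\P$. So the product of counting measure and~$\P$
is reversible for~$(Z_t)$. Reversing time and translating by~$y^{-1}$ gives
\[
 \E[F(Z_0,Z_t);X_t=y]=\E[F(Z_t,Z_0);X_t=y^{-1}].
\]
Now sum over~$y$. \qed

Call a measurable map $\Phi:\Gamma\times\Omega\to H$ \emph{admissible} if
$\Phi(gx,g\eta)=g\Phi(x,\eta)$ for all $g\in\Gamma$ and
$\E\|\Phi(o,\eta)\|^2<\infty$. We usually omit the argument~$\eta$. Let
$\partial_e\Phi(x)$ be the value of $\Phi(x)$ with~$e$ open minus its value
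with~$e$ closed. The \emph{walking energy} and the \emph{refreshing energy}
of~$\Phi$ are
\begin{align*}
 W(\Phi)&=\frac1\Delta\sum_{o'\sim o}
   \E\big[\eta(oo')\|\Phi(o')-\Phi(o)\|^2\big],\\
 R(\Phi)&=p(1-p)\sum_{e\in E}\E\|\partial_e\Phi(o)\|^2 .
\end{align*}
By the Efron--Stein inequality,
\begin{equation}\label{ES}
 \E\|\Phi(o)-\E\Phi(o)\|^2\le R(\Phi).
\end{equation}

\begin{prop}\label{p_var}
The limit~\eqref{defD} exists and, with the convention $0\cdot\infty=0$,
\begin{equation}\label{var}
 D(p,\mu)=\inf\big\{W(\Phi)+2\mu R(\Phi):\Phi\text{ admissible}\big\}.
\end{equation}
Moreover, $D(p,\mu)$ is nondecreasing in~$\mu$ and in~$p$.
\end{prop}

\noindent\textit{Proof.} We adapt the classical argument of~\cite{DFGW,Sp}.
The differences $f=\Phi-\iota$ are the square-integrable maps that are
equivariant for the linear part of the action. They form a Hilbert space with
scalar product $(f,f')=\E\langle f(o),f'(o)\rangle$. By Lemma~\ref{l_rev}, the
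semigroup of~$(Z_t)$ acts on this space by self-adjoint contractions
$e^{-tA}$. The quadratic form of~$A$ is $Q(f)=\frac12W(f)+\mu R(f)$. The space
contains the drift
\[
 u(x,\eta)=\frac1\Delta\sum_{y\sim x}\eta(xy)(\iota(y)-\iota(x)).
\]

Let $\varphi(t)=\E\|\iota(X_t)\|^2$. Using Dynkin's formula, then
Lemma~\ref{l_rev}, and then Dynkin's formula again, we get
\begin{align*}
 \varphi'(t)&=p+2\E\langle\iota(X_t)-\iota(X_0),u(Z_t)\rangle\\
 &=p-2\E\langle\iota(X_t)-\iota(X_0),u(Z_0)\rangle
  =p-2\int_0^t(u,e^{-sA}u)\,ds .
\end{align*}
The integrand is nonnegative, so $\varphi(t)/t$ converges. By the spectral
theorem, the limit is $\inf_f\{p-4(u,f)+2Q(f)\}$. Expanding the square and
using mass transport gives $W(\iota+f)=p-4(u,f)+W(f)$. Since
$R(\iota+f)=R(f)$, this proves~\eqref{var}, and monotonicity in~$\mu$ follows.

Let $p<p'$, and let $\zeta$ be an independent percolation with parameter~$q$,
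where $1-p'=(1-p)(1-q)$. Given $\Phi'$ admissible at~$p'$, let $\Phi(x,\eta)$
be the average of $\Phi'(x,\eta\vee\zeta)$ over~$\zeta$. Jensen's inequality
gives $W(\Phi)\le W(\Phi')$ and
$\E_p\|\partial_e\Phi(o)\|^2\le(1-q)^2\E_{p'}\|\partial_e\Phi'(o)\|^2$. As
$p(1-p)(1-q)^2\le p'(1-p')$, we also have $R(\Phi)\le R(\Phi')$. \qed

\begin{rmk}\label{r_cond}
On $\T$, let $\Phi_e$ denote the coordinate of~$\Phi$ at the edge~$e$. Mass
transport gives $\E\sum_x(\Phi_e(x)-\iota_e(x))^2<\infty$ and
\begin{equation}\label{coord}
 W(\Phi)=\frac1\Delta\sum_{e\ni o}\E\sum_{xy\in E}
 \eta(xy)\big(\Phi_e(y)-\Phi_e(x)\big)^2,
\end{equation}
with a similar formula for~$R$. Thus $\Phi_e$ is a potential on
$\Gamma\times\Omega$ with values $0$ and~$1$ at infinity in the two components
of $\T\setminus e$. So~\eqref{var} identifies the speed with an effective
conductance through~$e$.

This is the dynamic version of the formula in~\cite{GMPV}. Indeed, averaging
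that formula over the two orientations of the root edge turns it into
$v\,\E\xi=\E[(\xi^{-1}+\mathcal C_1^{-1}+\mathcal C_2^{-1})^{-1}]$. Here $v$ is
the speed, $\xi$ is the conductance of the edge, and
$\mathcal C_1,\mathcal C_2$ are the effective conductances of the two subtrees
that it separates.
\end{rmk}

\section{Main results}\label{s_main}
Recall that $G$ is a regular tree or $\Z^d$ with $d\ge11$, and that the
constants do not depend on $p$ or~$\mu$.

\begin{theo}\label{t_crit}
For all $\mu\in(0,1]$,
\[
 c\,\mu^{3/4}\le D(p_c,\mu)\le C\mu^{3/4}.
\]
\end{theo}

This is the case $p=p_c$ of the following uniform estimate.

\begin{theo}\label{t_sub}
For all $p\in[p_c/2,p_c]$ and $\mu\in(0,1]$,
\[
 D(p,\mu)\asymp\frac{\mu}{p_c-p+\mu^{1/4}} .
\]
\end{theo}

Above the critical point we have the following.

\begin{theo}\label{t_super}
Let $p\in[p_c,1]$ and $\mu\in(0,1]$.
\begin{itemize}
\item[(i)] We have $\mu^{3/4}\lesssim D(p,\mu)\lesssim\mu^{3/4}+(p-p_c)^3$.
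\item[(ii)] On $\T$ we have $D(p,\mu)\asymp\mu^{3/4}+(p-p_c)^3$.
\end{itemize}
\end{theo}

In particular, on both graphs $D\asymp\mu^{3/4}$ throughout the window
$|p-p_c|\le c\mu^{1/4}$. On~$\Z^d$ we do not prove that the upper bound in~(i)
is sharp beyond this window.

\begin{rmk}\label{r_static}
On $\Z^d$, the quantity $D(p,0)=\inf W$ is the effective conductivity of static
percolation. Letting $\mu\to0$ in~(i) shows that it is at most $C(p-p_c)^3$
for $p\ge p_c$ and $d\ge11$. The exponent~$3$ is the predicted mean-field
value~\cite{dG}.
\end{rmk}

\section{Proofs}\label{s_proofs}
The theorems follow from two statements about static percolation.

\begin{prop}\label{p_up}
\begin{itemize}
\item[(i)] There is $\delta>0$ such that, for every integer $r\ge2$ and every
$p\le p_c+\delta/r$, some admissible~$\Phi$ has $W(\Phi)\lesssim r^{-3}$ and
$R(\Phi)\lesssim r$.
\item[(ii)] For $p\in[p_c/2,p_c)$, some admissible~$\Phi$ has $W(\Phi)=0$ and
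$R(\Phi)\lesssim\chi$.
\end{itemize}
\end{prop}

\begin{prop}\label{p_low}
For $p\in[p_c/2,p_c)$, every admissible~$\Phi$ satisfies
\[
 R(\Phi)+\chi^4W(\Phi)\gtrsim\chi .
\]
\end{prop}

\noindent\textit{Proof of Theorems~\ref{t_crit} and~\ref{t_sub}.}
By~\eqref{var}, Proposition~\ref{p_up}(i) with $r=\lceil2\mu^{-1/4}\rceil$ gives
$D\lesssim\mu^{3/4}$, and part~(ii) gives $D\lesssim\mu/(p_c-p)$. This is the
upper bound.

For the lower bound, put $p'=\min\{p,\,p_c(1-\mu^{1/4}/2)\}$ and
$\chi=\chi(p')$. By~(F1), $\chi^{-1}\asymp p_c-p+\mu^{1/4}$, so
$\mu\chi^4\lesssim1$. At parameter~$p'$, Proposition~\ref{p_low} therefore gives
\[
 W+2\mu R\gtrsim\mu(\chi^4W+R)\gtrsim\mu\chi
\]
for every admissible map. Hence $D(p,\mu)\ge D(p',\mu)\gtrsim\mu\chi$. \qed

\noindent\textit{Proof of Theorem~\ref{t_super}.}
We may assume $\eps=p-p_c>0$. The lower bound in~(i) follows from monotonicity
in~$p$. For the upper bound, let
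$r=\lfloor\min\{\mu^{-1/4},\delta/\eps\}\rfloor$. If $r\ge2$, apply
Proposition~\ref{p_up}(i). Otherwise use $D\le W(\iota)\le1$.

For~(ii) it remains to show that $W(\Phi)\gtrsim\eps^3$ for every
admissible~$\Phi$. We use the usual flow built from the Galton--Watson
martingale, see~\cite{LP}. Fix $e=oo'$, orient the tree away from~$e$, and put
$\lambda=bp=1+b\eps$. Let $M(x)$ be the limit of $\lambda^{-n}$ times the
number of descendants of~$x$ that lie $n$ generations below~$x$ and are
connected to it. Then $\E M(x)=1$ and $\E M(x)^2\lesssim1/\eps$.

Send the current $\eta(e)M(o)M(o')$ from~$o$ to~$o'$. If $x$ lies $j\ge1$
generations below~$o'$ and is connected to it, send
$\eta(e)M(o)\lambda^{-j}M(x)$ into~$x$ from its parent. Below~$o$, use the
symmetric definition with the direction reversed. This flow~$\theta$ is
divergence free and is carried by open edges. Its mean energy satisfies
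\[
 \E\sum_{E}\theta^2\lesssim\eps^{-2}\sum_{j\ge0}\lambda^{j}\lambda^{-2j}
 \lesssim\eps^{-3}.
\]
Since $\Phi_e-\iota_e$ is a.s.\ square summable, its gradient is orthogonal
to~$\theta$. So the scalar product of~$\theta$ with the gradient of~$\Phi_e$ is
$\eta(e)M(o)M(o')$, which has mean~$p$. The Cauchy--Schwarz inequality
and~\eqref{coord} give $p^2\lesssim\eps^{-3}W(\Phi)$. \qed

We now prepare the proof of Proposition~\ref{p_up}. Fix an integer $r\ge2$.
Give the vertices i.i.d.\ labels~$U_y$, uniform on $[0,1]$ and independent
of~$\eta$. Call~$y$ a \emph{ghost} if $U_y\le r^{-2}$.

Let $B_k$ and $\partial B_k$ be the sets of vertices at $\ell$-distance at
most~$k$ and exactly~$k$ from~$o$; both are empty for $k<0$. We call
$\partial B_k$ level~$k$. For a neighbour~$o'$ of~$o$, define $\hat B_k$ and
$\partial\hat B_k$ in the same way using the distance from $\{o,o'\}$. Put
$\rho_k=\max_{y\in B_k}\|\iota(y)\|^2$ and
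\begin{align*}
 J_k&=\{\partial B_k\ne\emptyset,\ B_{k-r-1}\text{ contains no ghost}\},\\
 \hat J_k&=\{oo'\text{ is open},\ S\text{ and }S'\text{ meet }
   \partial\hat B_k,\ \hat B_k\text{ contains no ghost}\}.
\end{align*}

\begin{lmm}\label{l_mom}
Let $\delta\in(0,1]$, $p\le p_c+\delta/r$, and let $k,m\ge2$ be integers. Then
\[
 \E|B_k|^m\lesssim k^{2m-1}e^{C\delta k/r},\qquad
 \E\rho_k^m\lesssim k^{m-1}e^{C\delta k/r},
\]
with constants independent of~$\delta$.
\end{lmm}

\noindent\textit{Proof.} By monotonicity we may take $p=p_c+\delta/r$. Keep each
open edge independently with probability $p'/p$, where $p'=p_c(1-1/k)$. The
result is percolation with parameter~$p'$. Any $m$ open paths of length at
most~$k$ are all kept with probability at least $4^{-m}e^{-m\delta k/(p_cr)}$.
The bounds now follow from (F1) and~(F3) at~$p'$. \qed

\begin{lmm}\label{l_ghost}
If $p\le p_c+1/r$, then
\[
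 \P[J_k]\lesssim k^{-1}e^{-ck/r}\quad(k\ge1),\qquad
 \P[\hat J_k]\lesssim r^{-2}e^{-ck/r}\quad(k\ge r).
\]
\end{lmm}

\noindent\textit{Proof.} We first show, by the extrapolation idea
of~\cite{AB}, that
\begin{equation}\label{vol}
 \P[|K|\ge n]\lesssim n^{-1/2}\qquad\text{for }0<n\le r^2 .
\end{equation}
We may take $n\ge1$ and $p=p_c+1/r$. Mark each vertex independently with
probability~$1/n$, and let $q$ be the probability that~$K$ contains a mark.
Couple the parameters $p_c$ and~$p$ monotonically. If $K$ contains a mark, then
either the critical cluster of~$o$ does, or one of its boundary edges is open
at level~$p$ and leads to a mark by a path avoiding that cluster. Conditioning
on the critical cluster and using~(F2), we get
\[
 q\le\E_{p_c}\min\{1,(1/n+Cq/r)|K|\}\lesssim(1/n+q/r)^{1/2}.
\]
Thus $q\lesssim n^{-1/2}+1/r$, which implies~\eqref{vol}.

Next we bound arm probabilities by the thin level argument of Kozma and
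Nachmias~\cite{KN}. Let $a_1(k)$ be the supremum, over subgraphs of~$G$, of the
probability that $\partial B_k\ne\emptyset$ for percolation on that subgraph.
Let $a_2(k)$ be the probability that $oo'$ is open and both $S$ and~$S'$ meet
$\partial\hat B_k$.

Explore the levels one at a time, starting from $o$ or from $\{o,o'\}$. Let
$\F_i$ record the labels in the levels below~$i$ and the states of the edges
touching those levels. This determines level~$i$ and, in the second case, its
division into sides. A geodesic that continues from level~$i$ uses only
unexplored edges, and is a geodesic in the unexplored subgraph. So, given
$\F_i$, the probability that some geodesic passes through a specified
subset~$L$ of level~$i$ and continues for $k$ more steps is at most
\begin{equation}\label{star}
 |L|\,a_1(k).
\end{equation}

Let $k\le r$ and $\beta\in(0,1]$. If level~$3k$ is nonempty, then either
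$|K|\ge\beta k^2$, or some level in $[k,2k)$ has fewer than $\beta k$ vertices.
Applying~\eqref{star} at the first such level gives
\[
 a_1(3k)\le\frac{C}{\sqrt\beta\,k}+\beta k\,a_1(k)^2 .
\]
Take $\beta=C_1^{-4/3}$ with $C_1$ large. If $ka_1(k)\le C_1$, then
$3ka_1(3k)\le3(C+1)C_1^{2/3}\le C_1$. By induction over powers of~$3$ and
monotonicity, there is a constant~$C_2$ with $a_1(k)\le C_2/k$ for all
$k\le r$.

Apply the same alternative to $S$ and to~$S'$. These sets are connected and
disjoint, so by the BK inequality and~\eqref{vol}, both have size at least
$\beta k^2$ with probability at most $C/(\beta k^2)$. Therefore
\[
 a_2(3k)\le\frac{C}{\beta k^2}+2C_2\beta\,a_2(k).
\]
Choosing now $\beta=1/(36C_2)$ and iterating, we obtain
$a_2(r)\lesssim r^{-2}$.

Finally, condition on~$\F_j$, and consider the event that level $j+2r$ is
nonempty and the levels $j,\dots,j+2r-1$ contain no ghost. If some level in
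$[j,j+r)$ has at most $r/(2C_2)$ vertices, then by~\eqref{star} the exploration
continues for $r$ steps from the first such level with probability at
most~$1/2$. Otherwise these levels contain at least $r^2/(2C_2)$ vertices, and
none of them is a ghost with probability at most $e^{-1/(2C_2)}$. So the
event, which belongs to $\F_{j+2r}$, has conditional probability at most
$1-c$. Using this for $j=r,3r,5r,\dots$ gives
\[
 \P[J_k]\lesssim a_1(\min\{k,r\})\,e^{-ck/r},\qquad
 \P[\hat J_k]\lesssim a_2(r)\,e^{-ck/r}.
\]
The lemma follows after decreasing~$c$. \qed

\noindent\textit{Proof of Proposition~\ref{p_up}.}
(i) The \emph{cost} of a ghost $y\in\K(x)$, seen from~$x$, is
\[
 c_x(y)=\ell(x,y)+r^3U_y\in[\ell(x,y),\ell(x,y)+r].
\]
The \emph{target} $Y(x)$ is the ghost of least cost. If $\K(x)$ contains no
ghost, it is a.s.\ finite, and we let $Y(x)$ be its vertex of least label. Set
\[
 \Phi(x,\eta)=\E[\iota(Y(x))\mid\eta].
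\]
This map is equivariant. Since a ghost in $B_{k-r-1}$ has cost less than~$k$,
\begin{equation}\label{far}
 \{\ell(o,Y(o))\ge k\}\subset J_k .
\end{equation}
We choose $\delta$ so small that, in the estimates below, the factors
$e^{C\delta k/r}$ from Lemma~\ref{l_mom} are absorbed by the factors
$e^{-ck/r}$ from Lemma~\ref{l_ghost}. In particular,
$\E\|\Phi(o)\|^2\le\sum_{k=1,2,4,\dots}(\E\rho_{2k}^2\,\P[J_k])^{1/2}<\infty$,
so $\Phi$ is admissible.

\medskip\noindent\textbf{Claim 1.} $W(\Phi)\lesssim r^{-3}$.

\medskip\noindent\textit{Proof of the claim.}
Fix $\eta$ with $oo'$ open. The difference $c_{o'}-c_o$ equals $1$ on~$S$ and
$-1$ on~$S'$. Suppose that $Y(o)=y$ and $Y(o')=y'$ with $y\ne y'$. Then both
are ghosts, $y\in S$, $y'\in S'$, and $|c_o(y)-c_{o'}(y')|\le1$. For given
$y,y'$, these conditions on $U_y$ and~$U_{y'}$ hold with probability at most
$r^{-2}\cdot2r^{-3}$.

Let $k$ be the least of the numbers $16r,32r,64r,\dots$ with
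$y,y'\in\hat B_k$. Suppose that $k\ge32r$. The levels of $y$ and~$y'$ differ by
at most $r+1$, so both exceed $k/2-r-1\ge k/4+r+1$. A ghost in $\hat B_{k/4}$
would then cost less than~$y$ from~$o$. Hence $\hat J_{k/4}$ occurs, and this
event does not involve $U_y$ or~$U_{y'}$. It follows that
\begin{equation}\label{grad}
 \|\Phi(o')-\Phi(o)\|\le2r^{-5}\Big(\Xi_{16r}
 +\sum_{k=32r,64r,\dots}\P[\hat J_{k/4}\mid\eta]\,\Xi_k\Big),
\end{equation}
where
\[
 \Xi_k=\sum_{y\in S\cap\hat B_k}\ \sum_{y'\in S'\cap\hat B_k}
 \|\iota(y)-\iota(y')\| ,
\]
and $\Xi_k=0$ if $oo'$ is closed.

Let $m\in\{2,4\}$. If $y_1,\dots,y_m\in S\cap\hat B_k$ and
$y_1',\dots,y_m'\in S'\cap\hat B_k$, then the increasing events
$\{\ell(o,y_i)\le k\ \forall i\}$ and $\{\ell(o',y_i')\le k\ \forall i\}$ occur
disjointly. By the BK inequality, $\E\Xi_k^m$ can only increase if the two
sides are replaced by independent balls of radius~$k$ around $o$ and~$o'$. The
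Cauchy--Schwarz inequality and Lemma~\ref{l_mom} then give
\[
 \E\Xi_k^m\lesssim\E\big[|B_k|^m(1+\rho_k)^{m/2}\big]\,\E|B_k|^m
 \lesssim k^{9m/2-2}e^{C\delta k/r}.
\]
The $L^2$ norm of a term of the sum in~\eqref{grad} is at most
$(\P[\hat J_{k/4}]\,\E\Xi_k^4)^{1/4}$. Therefore
\[
 W(\Phi)^{1/2}\lesssim r^{-5}\Big(r^{7/2}
 +\sum_{k=32r,64r,\dots}r^{-1/2}k^4e^{-ck/r}\Big)\lesssim r^{-3/2},
\]
which proves the claim. \qed

\noindent\textbf{Claim 2.} $R(\Phi)\lesssim r$.

\medskip\noindent\textit{Proof of the claim.}
Write $Y=Y(o)$, and choose a geodesic~$\gamma$ from $o$ to~$Y$. Let $Y_e$ be
the target of~$o$ after the edge~$e$ is closed, and let $\ell_e$ be its
distance from~$o$ in that configuration. Closing an edge shrinks the cluster
and does not decrease any cost, so $Y_e=Y$ unless $e\in\gamma$. By Jensen's
inequality,
\begin{equation}\label{Rpath}
 R(\Phi)\le\E\sum_{e\in\gamma}\|\iota(Y)-\iota(Y_e)\|^2 .
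\end{equation}
For $k=1,2,4,\dots$, let $N_k$ be the number of $e\in\gamma$ with
$k\le\max\{|\gamma|,\ell_e\}<2k$. For such~$e$, both $Y$ and~$Y_e$ lie
in~$B_{2k}$. Also $N_k\le2k$. Hence
\begin{equation}\label{RN}
 R(\Phi)\le4\sum_k\E[N_k\rho_{2k}]
 \le4\sum_k\big(2k\,\E N_k\,\E\rho_{2k}^2\big)^{1/2}.
\end{equation}

Call $e\in\gamma$ \emph{bad} if $|\gamma|<2k$ and $J_k$ occurs after~$e$ is
closed. Let $N_k'$ be the number of bad edges. By~\eqref{far},
$N_k\le2k\mathbf 1_{J_k}+N_k'$. For each bad~$e$, choose a geodesic $\gamma_e$
of length~$k$ from~$o$ in the configuration with~$e$ closed.

Now delete each open edge independently with probability $1/(2k)$. With
probability at least $c/k$, the edge~$e$ is deleted and all other edges of
$\gamma\cup\gamma_e$ are kept. These events are disjoint for different
bad~$e$. On each of them the thinned configuration satisfies~$J_k$, because
$\gamma_e$ is still a geodesic and balls have only shrunk.
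Lemma~\ref{l_ghost}, applied to the thinned configuration, gives
$(c/k)\E N_k'\lesssim k^{-1}e^{-ck/r}$. Thus $\E N_k\lesssim e^{-ck/r}$, and
\eqref{RN} yields
$R(\Phi)\lesssim\sum_{k=1,2,4,\dots}ke^{-ck/r}\lesssim r$. \qed

(ii) Let $Y(x)$ be the vertex of least label in~$\K(x)$, and define $\Phi$ as
before. Then $\Phi(x)$ is the barycentre of $\iota(\K(x))$, so $W(\Phi)=0$.
The bound~\eqref{Rpath} still holds. With~(F3), it gives
\[
 R(\Phi)\le4\,\E\Big[\ell(o,Y)\max_{y\in K}\|\iota(y)\|^2\Big]
 \lesssim\big(\chi\,\E\ell(o,Y)^2\big)^{1/2}.
\]
It remains to show $\E\ell(o,Y)^2\lesssim\chi$. Take $r=\lceil2\chi\rceil$.
Counting pairs of vertices on a geodesic and using the BK inequality, we get
$\E\sum_{y\in K}\ell(o,y)^2\le2\chi^3$. Since $Y$ is uniform in~$K$, the event
$\{|K|\ge r^2\}$ contributes at most $2\chi^3/r^2$. A cluster with $|K|<r^2$
contains no ghost with probability at least~$1/4$. Hence
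$\P[\partial B_k\ne\emptyset,|K|<r^2]\le4\P[J_k]$, and the event $\{|K|<r^2\}$
contributes at most $\sum_{k\ge1}8k\,\P[J_k]\lesssim r$. \qed

We turn to Proposition~\ref{p_low}. From now on $p\in[p_c/2,p_c)$, the
map~$\Phi$ is admissible, and we write $W=W(\Phi)$ and $R=R(\Phi)$. For
connected $x,y$, choose a geodesic $\gamma(x,y)$ from $x$ to~$y$ equivariantly,
for instance the lexicographically first one.

\begin{lmm}\label{l_path}
We have
\[
 \E\sum_{y\in K}(\chi+\ell(o,y))\,\|\Phi(y)-\Phi(o)\|\lesssim\chi^4\sqrt W .
\]
\end{lmm}

\noindent\textit{Proof.} Apply the triangle inequality along $\gamma(o,y)$, and
then mass transport. If $\gamma(x,y)$ steps from $o$ to~$o'$, then $x\in S$,
$y\in S'$ and $\ell(x,y)=\ell(o,x)+1+\ell(o',y)$. So the left side is at most
$\sum_{o'\sim o}\E[\|\Phi(o')-\Phi(o)\|\,\Theta_{o'}]$, where
\[
 \Theta_{o'}=\sum_{x\in S}\sum_{y\in S'}\big(\chi+1+\ell(o,x)+\ell(o',y)\big)
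\]
if $oo'$ is open, and $\Theta_{o'}=0$ otherwise. By the Cauchy--Schwarz
inequality, it suffices to show $\E\Theta_{o'}^2\lesssim\chi^8$.

Take breadth-first spanning trees of $S$ and~$S'$, rooted at $o$ and~$o'$.
Then $1+\ell(o,x)$ counts the vertices on the tree path from $o$ to~$x$. Given
$x_1,x_2\in S$ and $y_1,y_2\in S'$, the tree paths to these points split at the
two branch points into six edge-disjoint open paths, possibly of length zero.
Marking two more vertices on them gives eight such paths, in a bounded number
of arrangements. Apply the BK inequality and sum over the endpoints, starting
from the leaves. Each path contributes a factor~$\chi$. Hence
$\E\Theta_{o'}^2\lesssim\chi^2\cdot\chi^6+\chi^8$. \qed

\noindent\textit{Proof of Proposition~\ref{p_low} for~$\T$.}
We replace $\iota$ by a harmonic embedding. Let $h_e(x)$ be the probability
that simple random walk on the whole tree, started at~$x$, eventually stays in
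the component of $\T\setminus e$ that does not contain~$o$. If the nearer
endpoint of~$e$ is at distance~$j$ from~$x$, then
$|h_e(x)-\iota_e(x)|=b^{-j}/(b+1)$. Thus $h(x)-\iota(x)$ is bounded in
$\ell^2(E)$, and its $\ell^1$ norm along any self-avoiding path is bounded too.
The map~$h$ is equivariant.

Put $w(y)=h(y)-h(o)$. Let $j=j(y,y')$ be the number of edges common to the
paths from~$o$ to~$y$ and to~$y'$. The bounds just noted give the first of the
estimates
\begin{equation}\label{w}
 |\langle w(y),w(y')\rangle|\lesssim j+1,\qquad \|w(y)\|^2\ge|y|/9 .
\end{equation}
The second holds because $w_e(y)\ge(b-1)/(b+1)$ for every~$e$ on the path
from~$o$ to~$y$.

Let $f=\Phi-h$ and $\Lambda=\sum_{y\in K}w(y)$. By mass transport,
\begin{equation}\label{tree}
 \sum_yp^{|y|}\|w(y)\|^2
 =\E\sum_{y\in K}\langle\Phi(y)-\Phi(o),w(y)\rangle
  +2\,\E\langle f(o),\Lambda\rangle .
\end{equation}
By~\eqref{w}, the left side is at least $c\chi^2$. Also
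$\|w(y)\|\lesssim\chi^{-1/2}(\chi+|y|)$, so Lemma~\ref{l_path} bounds the first
term on the right by $C\chi^{7/2}\sqrt W$.

For the second term, expand in the orthonormal basis
$\prod_{e\in L}(\eta(e)-p)/\sqrt{p(1-p)}$ of $L^2(\P)$, indexed by the finite
sets $L\subset E$. Then $R=\sum_L|L|\,\|\hat f(L)\|^2$, where $\hat f$ denotes
the coefficients of~$f(o)$. Since each~$h_e$ is harmonic, $w$ sums to zero
over every sphere around~$o$, and so $\E\Lambda=0$. Therefore
\[
 \big(\E\langle f(o),\Lambda\rangle\big)^2
 \le R\sum_{L\ne\emptyset}\frac{\|\hat\Lambda(L)\|^2}{|L|}.
\]
Put $s=(1-p)/p$. The coefficient of $\1{o\lr y}$ at~$L$ is $p^{|y|}s^{|L|/2}$
if $L$ is contained in the path from $o$ to~$y$, and zero otherwise. Hence
\[
 \sum_{L\ne\emptyset}\frac{\|\hat\Lambda(L)\|^2}{|L|}
 =\sum_{y,y'}\langle w(y),w(y')\rangle\,p^{|y|+|y'|}
  \sum_{i=1}^{j}\binom ji\frac{s^i}{i}.
\]
Using $1/i\le2/(i+1)$, the inner sum is at most
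$2(1+s)^{j+1}/((j+1)s)\lesssim p^{-j}/(j+1)$. By~\eqref{w}, the whole
expression is at most
\[
 C\sum_{y,y'}p^{|y|+|y'|-j}=C\,\E|K|^2\lesssim\chi^3 .
\]
Now~\eqref{tree} gives $\chi^2\lesssim\chi^{7/2}\sqrt W+\chi^{3/2}\sqrt R$,
which is the assertion. \qed

\noindent\textit{Proof of Proposition~\ref{p_low} for~$\Z^d$.}
Let $o'=(1,0,\dots,0)$, $e=oo'$ and $K'=\K(o')$. Since
$\E[\Phi(o')-\Phi(o)]=o'$, the bound~\eqref{ES} shows that
$\E[\eta(e)(\Phi(o')-\Phi(o))]$ is within $2\sqrt R$ of~$po'$. Hence
$p\le\sqrt{\Delta W}+2\sqrt R$. This proves the proposition when $\chi$ is
bounded, so we may assume that $\chi$ is large.

We regard clusters as graphs. For a finite connected subgraph~$A$ of~$\Z^d$
and $x\in A$, define
\[
 \Psi_x(A)=\E[\Phi(x)\mid\K(x)=A],\qquad
 \Psi(A)=\frac1{|A|}\sum_{x\in A}\Psi_x(A).
\]
Then $\Psi(A+z)=\Psi(A)+z$. We estimate from both sides the quantity
\[
 I=\E\big[|K|\,|K'|\,\|\Psi(K')-\Psi(K)\|;\,K\ne K'\big].
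\]

\noindent\textbf{Claim 3.} $I\gtrsim\chi^{5/2}$.

\medskip\noindent\textit{Proof of the claim.}
Let $\mathbb Q$ be the measure with density $|K||K'|\1{K\ne K'}$ with respect
to~$\P$. By Russo's formula and translation invariance, its total mass is
$(1-p)\chi'(p)/(2d)$. By~(F1), this is at least $c_1\chi^2$ for a constant
$c_1>0$.

Let $\nu$ be the number of edges of~$\Z^d$ between $K$ and~$K'$. The
tree-graph bound gives $\sum_x\P[x,u\in K]\le\chi\tau^{*2}(u)$. By the BK
inequality and~(F4),
\[
 \int\nu\,d\mathbb Q\le\chi^2\sum_u\sum_{v\sim u}
 \tau^{*2}(u)\,\tau^{*2}(v-o')\lesssim\chi^2 .
\]
So there is a constant~$M$ with $\mathbb Q[\nu\le M]\ge c_1\chi^2/2$.

For disjoint $A\ni o$ and $A'\ni o'$ with $\nu$ edges between them,
\[
 \P[K=A,K'=A']=(1-p)^{-\nu}\,\P[K=A]\,\P[K'=A'].
\]
Therefore, for $s\ge1$,
\begin{equation}\label{close}
 \mathbb Q\big[\nu\le M,\ \|\Psi(K')-\Psi(K)\|\le s\big]
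 \lesssim\chi\sup_{a\in\R^d}\E\big[|K|;\,\|\Psi(K)-a\|\le s\big].
\end{equation}
To bound the expectation, let $A$ run over representatives of the translation
classes of finite connected subgraphs. Let $P_A$ be the probability that~$A$
is a cluster. For each $x\in A$ we have $\P[K=A-x]=P_A$. Let $n_A$ be the
number of $x\in A$ with $\|\Psi(A)-x-a\|\le s$. Any two such points are within
distance~$2s$. So the expectation in~\eqref{close} equals
\[
 \sum_AP_A|A|\,n_A
 \le\Big(\sum_AP_A|A|^2\Big)^{1/2}\Big(\sum_AP_An_A^2\Big)^{1/2}
 \le\Big(\chi\sum_{|z|\le2s}\tau(z)\Big)^{1/2}.
\]
By~(F4) this is at most $Cs\sqrt\chi$. Take $s=c_2\sqrt\chi$ with $c_2$ small;
then $s\ge1$ as $\chi$ is large. The left side of~\eqref{close} is now at most
$c_1\chi^2/4$, and so $I\ge s\,c_1\chi^2/4$. \qed

\noindent\textbf{Claim 4.} $I\lesssim\chi^2\sqrt R+\chi^4\sqrt W$.

\medskip\noindent\textit{Proof of the claim.}
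Let $w=w(K,K')$ be the unit vector in the direction of $\Psi(K')-\Psi(K)$, with
$w=0$ if this difference vanishes. In particular $w=0$ if $K=K'$. Then
$I=I_1+I_2-I_3$, where
\begin{align*}
 I_1&=\E\sum_{x\in K}\sum_{y\in K'}\langle w,\Phi(y)-\Phi(x)\rangle,\\
 I_2&=\E\sum_{x\in K}|K'|\,\langle w,\Phi(x)-\Psi_x(K)\rangle,\\
 I_3&=\E\sum_{y\in K'}|K|\,\langle w,\Phi(y)-\Psi_y(K')\rangle .
\end{align*}

Consider $I_1$. On $\{K\ne K'\}$ the edge~$e$ is closed. Let $\eta^e$ be the
configuration with~$e$ opened. Then
\[
 \Phi(y,\eta)-\Phi(x,\eta)
 =\big[\Phi(y,\eta^e)-\Phi(x,\eta^e)\big]+\partial_e\Phi(x)-\partial_e\Phi(y).
\]
In $\eta^e$, every open path from $x\in K$ to $y\in K'$ uses~$e$. Passing from
$\eta$ to~$\eta^e$ changes the measure by a bounded factor. By mass transport
and Lemma~\ref{l_path}, the bracket therefore contributes at most
\begin{align*}
 C\,\E\sum_{x\lr y}\1{e\in\gamma(x,y)}\|\Phi(y)-\Phi(x)\|
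 &\lesssim\E\sum_{y\in K}\ell(o,y)\|\Phi(y)-\Phi(o)\|\\
 &\lesssim\chi^4\sqrt W .
\end{align*}
Conditioning on~$K$ gives
$\E[|K||K'|^2;K\ne K']\le\chi\,\E|K|^2\lesssim\chi^4$. Translation invariance
gives $\sum_x\E\|\partial_e\Phi(x)\|^2\lesssim R$. By the Cauchy--Schwarz
inequality, the term $\partial_e\Phi(x)$ contributes at most $C\chi^2\sqrt R$,
and so does $\partial_e\Phi(y)$.

It remains to bound~$I_2$, since $I_3$ is treated in the same way. For
$v\notin K$, put $F_v=|\K(v)|\,w(K,\K(v))$. By mass transport,
\[
 I_2=\E\langle\Phi(o)-\Psi_o(K),\Lambda\rangle,\qquad
 \Lambda=\sum_{u\in K:\,u+o'\notin K}F_{u+o'} .
\]
Since $\Psi_o(K)=\E[\Phi(o)\mid K]$, we may centre $\Lambda$ given~$K$.
With~\eqref{ES}, this gives
\begin{equation}\label{I2}
 I_2^2\le R\;\E\big\|\Lambda-\E[\Lambda\mid K]\big\|^2 .
\end{equation}

Given~$K$, the edges not touching~$K$ are independent. Moreover $F_v$ is a
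function of $\K(v)$ with $\|F_v\|\le|\K(v)|$. To bound the conditional
covariance of $F_v$ and~$F_{v'}$, take an independent percolation $\tilde\eta$
on the complement of~$K$, with clusters $\tilde\K(\cdot)$. Use $\eta$ on the
edges touching $\K(v)$ and $\tilde\eta$ elsewhere. The spliced configuration
has the same law as~$\eta$ and the same cluster of~$v$. Its cluster of~$v'$
equals $\tilde\K(v')$ if $\K(v)\cap\tilde\K(v')=\emptyset$. Otherwise it equals
$\K(v)$ when $v'\in\K(v)$, and is contained in $\tilde\K(v')$ when
$v'\notin\K(v)$. So the covariance is at most
\[
 \E\big[|\K(v)|^2;\,v'\in\K(v)\big]
 +2\,\E\big[|\K(v)|\,|\tilde\K(v')|;\,\K(v)\cap\tilde\K(v')\ne\emptyset\big].
\]
Both expectations increase if we compute them on all of~$\Z^d$. Put $z=v'-v$.
By the tree-graph bounds, the first is at most
$\chi^3\tau^{*2}(z)+2\chi^2\tau^{*3}(z)$. Summing over a point of the
intersection, the second is at most $\chi^2\tau^{*4}(z)$. Similarly
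$\sum_u\P[u,u+z\in K]\le\chi\tau^{*2}(z)$. Altogether,
\begin{align*}
 \E\big\|\Lambda-\E[\Lambda\mid K]\big\|^2
 &\lesssim\sum_z\chi\tau^{*2}(z)\big(\chi^3\tau^{*2}(z)+\chi^2\tau^{*4}(z)\big)\\
 &=\chi^4\tau^{*4}(o)+\chi^3\tau^{*6}(o).
\end{align*}
By~(F4), $\tau^{*4}(o)\lesssim1$ and
$\tau^{*6}(o)\le\chi\sup_x\tau^{*5}(x)\lesssim\chi$. So~\eqref{I2} gives
$|I_2|\lesssim\chi^2\sqrt R$. \qed

Claims 3 and 4 give $\sqrt\chi\lesssim\sqrt R+\chi^2\sqrt W$. This completes
the proof of Proposition~\ref{p_low}. \qed

\section{Open questions}\label{s_open}
\begin{itemize}
\item[1.] We expect Theorem~\ref{t_super}(ii) to hold on~$\Z^d$ for $d\ge11$.
By monotonicity in~$\mu$, it would be enough to prove the static bound
$D(p,0)\gtrsim(p-p_c)^3$, which is the converse of Remark~\ref{r_static}.

\item[2.] Does $\mu^{-3/4}D(p_c+s\mu^{1/4},\mu)$ converge as $\mu\to0$, for
each fixed $s\in\R$?

\item[3.] \textbf{Question:} Is the critical speed of order $\mu^{3/4}$ on every
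nonamenable transitive graph? Our argument uses that the distance on a tree is
the square of a Hilbert distance.

\item[4.] \textbf{Problem:} Determine the exponent of $D(p_c,\mu)$ on~$\Z^2$.
Proposition~\ref{p_var} holds there too, with the same proof.
\end{itemize}

\end{document}
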